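# Finite p-groups acting on manifolds: linearity, small orbits, and Jordan bounds for Cremona groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a finite p-group acting faithfully on a closed connected almost complex n-fold with a Chern number prime to p embeds in $\mathrm{GL}_n(\mathbb C)$. This answers a question of Haution. We also bound the smallest orbit of an arbitrary p-group action by a dimensional constant times the square of any nonzero equivariant index. The exponent 2 is optimal. Finally, we give explicit Jordan bounds for p-subgroups of Cremona groups in all dimensions, optimal up to a logarithmic factor in the exponent.

## 1. Introduction

Throughout, $p$ is a prime, $\nu$ is the $p$-adic valuation, and $P$ is a finite $p$-group. Dimensions are complex dimensions. Actions on almost complex manifolds are smooth and preserve the structure. We write $\chi(X,E)=\int_X \mathrm{ch}(E)\,\mathrm{td}(X)$.

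### Linearity and fixed points

An abelian $p$-group acting on a closed almost complex manifold with a Chern number prime to $p$ has a fixed point (Conner–Floyd, tom Dieck [tD]). This fails for nonabelian groups.

For smooth *projective* $n$-folds, Haution [H2] proved that a Chern number prime to $p$ forces $P$ to act through a subgroup of $\mathrm{GL}_n(\mathbb C)$. He deduced a fixed point theorem. His proof rests on the Karpenko–Merkurjev theorem on essential dimension [KM], and he asks in the introduction of [H2] whether the fixed point theorem holds for almost complex manifolds. Gettig's recent results [Ge] cover smooth actions for odd $p$ and $n\le p-1$.

We answer Haution's question affirmatively.

**Theorem A.** Let $X$ be a closed almost complex manifold of dimension $n$ with a Chern number prime to $p$, and let $P$ act on $X$.

1. If $X$ is connected and the action is faithful, then $P$ embeds in $\mathrm{GL}_n(\mathbb C)$.
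2. If $n$ is smaller than the least dimension of a complex representation of $P$ with nonabelian image, then $X^P\neq\emptyset$.

### Small orbits

Kollár and Zhuang [KZ] proved that an abelian $p$-group acting on a smooth projective $n$-fold has an orbit of size at most $p^{\nu(\chi(\mathcal O_X))+n/(p-1)}$. They also showed that the key step of their proof fails for nonabelian groups. For those, combining [H2] with [KZ] gives a bound that is exponential in the $p$-part of $\chi(\mathcal O_X)$, in the projective case only. We obtain a quadratic bound.

**Theorem B.** Let $P$ act on a closed almost complex manifold $X$ of dimension $n$. Let $E\in K_P(X)$ satisfy $\chi(X,E)\ne0$. Then some $x\in X$ satisfies
$$\nu([P:P_x])\le 2\,\nu(\chi(X,E))+\sum_{d=1}^{n}\Big\lfloor \frac{2d}{p-1}\Big\rfloor .$$
The coefficient $2$ is optimal for every $p$ and every $n\geq1$. For $p>2n+1$ the bound is attained.

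The Todd genus and all Chern numbers have the form $\chi(X,E)$.

### Cremona groups

Finite subgroups of the Cremona group $\mathrm{Cr}_n=\mathrm{Bir}(\mathbb P^n_{\mathbb C})$ have abelian subgroups of bounded index (Prokhorov–Shramov [PS1], Birkar [B]). The proof gives no explicit bound. Explicit bounds are known for $n\le3$ [PS2].

Put
$$m=\lfloor n/(p-1)\rfloor .$$
For $p$-subgroups of $\mathrm{Cr}_n$, the best general results known to me are these.

- If $m=0$, they are abelian (Xu [X], using [H1]).
- They embed in $\mathrm{GL}_N(\mathbb C)$ with $N=np^m$ (Haution [H2]). This yields an abelian subgroup of index at most $p^{\nu(N!)}$, which is doubly exponential in $m$.

**Theorem C.** Let $X$ be a smooth connected complex projective variety of dimension $n$ with $p\nmid\chi(\mathcal O_X)$, for example a rationally connected variety. Let $P\subset \mathrm{Bir}(X)$, and assume $m\ge1$.

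1. $P$ has an abelian subgroup of index at most $p^{e}$, where
$$e=\min\{\,m(m+1)/2,\ \ 8m\log_2(4m)\,\}.$$
2. The derived length of $P$ is at most $1+2\log_2(4m)$.
3. Every subquotient of $P$ with cyclic centre embeds in $\mathrm{GL}_{p^m}(\mathbb C)$.

Conversely, $\mathrm{Cr}_n$ contains a $p$-group with no abelian subgroup of index less than $p^{m+\nu(m!)}$.

So the optimal index is exactly $p$ when $p-1\le n<2(p-1)$. For example, every finite $3$-subgroup of $\mathrm{Cr}_3$ has an abelian subgroup of index at most $3$. Multiplying over $p\le n+1$ shows that finite nilpotent subgroups of $\mathrm{Cr}_n$ have abelian subgroups of index $\exp(O(n\log^2 n))$.

I do not know whether the logarithm in (1) can be removed. The theorem does not give a Jordan constant for non-nilpotent groups.

Let $p_+^{1+2k}$ be the central product of $k$ copies of the unitriangular group $U_3(\mathbb F_p)$. Dolgachev [D] records the bounds $2k(p-1)/p\le n\le kp$ for the least $n$ with $p^{1+2k}_+\subset\mathrm{Cr}_n$. The upper bound is due to Reichstein. In addition, [H2] gives $p^k\le np^m$.

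**Corollary D.** The least $n$ with $p_+^{1+2k}\subset \mathrm{Cr}_n$ is $k(p-1)$.

### Method

The idea comes from Ganter's orbifold Tate $K$-theory [Ga]. On the inertia groupoid, a group element becomes central and acts trivially on the space. One then works with series in $q$ whose exponents record its eigenvalues. This is Ganter's *rotation condition*, and power operations preserve it.

The index of such a series has coefficients that are virtual representations with prescribed central character. For $p$-groups this forces strong divisibility. Theorem A applies this to series of exterior powers. Theorem B sums over the inertia groupoid and expands the total symmetric power of the conormal bundle. Theorem C combines the divisibility with an induction on dimension.

## 2. Two tools

Let $P$ act on a closed almost complex manifold $W$. A class $E\in K_P(W)$ has an equivariant index $\chi_P(W,E)\in R(P)$, of dimension $\chi(W,E)$ [AS]. For a coherent sheaf on a projective variety, this is the alternating sum of its cohomology groups. We omit $W$ when it is clear.

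Let $K\subset P$ be a central subgroup. For a character $\lambda$ of $K$, let $\operatorname{ind}(\lambda)$ be the least dimension of an irreducible representation of $P$ on which $K$ acts by $\lambda$. If $K$ acts trivially on $W$ and by $\lambda$ on $E$, we say that $E$ has *weight* $\lambda$. Then $K$ also acts by $\lambda$ on $\chi_P(E)$. Irreducible representations of $P$ have $p$-power dimension, so
$$E\text{ has weight }\lambda\quad\Longrightarrow\quad \operatorname{ind}(\lambda)\mid\chi(E). \tag{1}$$

Let $N$ be a bundle of rank $r$ with Chern roots $x_j$. Put
$$\gamma_k(N;q)=\sum_{i=0}^k(-1)^{k-i}\binom{r-i}{k-i}\,\Lambda^iN\;q^i .$$
The Chern character of $\gamma_k(N;e^t)$ is the $k$th elementary symmetric function $e_k$ of the $e^{x_j+t}-1$. Give $t$ and each $x_j$ degree one. Then
$$\mathrm{ch}\,\gamma_k(N;e^t)=e_k(x_1+t,\dots,x_r+t)+\text{terms of higher degree}. \tag{2}$$
In particular, $\mathrm{ch}\,\gamma_k(N;1)=c_k(N)+{}$terms of higher degree.

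## 3. Proof of Theorem A

**Lemma 3.1.** Let $g=(q-1)^b\,w$, where $w\in\mathbb Z[q]$ and $p\nmid w(1)$. Suppose $p^a$ divides the coefficient of $q^k$ in $g$ whenever $p\nmid k$. Then $p^a\mid b$.

*Proof.* We may assume $a,b\ge1$. Work over $\mathbb Z/p^a$, where $g=h(q^p)$ for a polynomial $h$ that is nonzero modulo $p$.

Weierstrass preparation in $(\mathbb Z/p^a)[[y-1]]$ gives $h(y)=D(y)U(y)$. Here $U$ is a unit, and $D$ is monic and congruent to a power of $y-1$ modulo $p$. Then $D(q^p)$ is monic and congruent to a power of $q-1$ modulo $p$.

By uniqueness of the Weierstrass factorization of $g$, we have $(q-1)^b=D(q^p)$. Hence $p\mid b$, and the coefficient $-b$ of $q^{b-1}$ vanishes in $\mathbb Z/p^a$. ∎

We now prove part (1), assuming $P\ne1$. Let $C\cong(\mathbb Z/p)^s$ be the group of central elements of order dividing $p$, and let $\widehat C$ be its character group, written additively.

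**Step 1: a fixed component.** Over a component $W$ of $X^C$, decompose $TX|_W=\bigoplus_{\lambda\in\widehat C}N_\lambda$ into weights.

Let $c$ be a monomial of degree $n$ in the $C$-equivariant Chern classes of $TX$, with $p\nmid\int_Xc$. The localization formula (see [AP]) states that
$$\int_Xc=\sum_W\int_W \frac{c}{e(N_{W/X})} .$$
It holds in $H^*(BC;\mathbb F_p)$ after inverting the first Chern classes of the nontrivial characters.

Since $C$ is central, components in one $P$-orbit contribute equally. So some $P$-invariant component $W$ has nonzero contribution. Put $d=\dim W$. The contribution is a linear combination of ordinary Chern numbers of the $N_\lambda$. Hence there is a monomial $u$ of degree $d$ in the Chern classes of the $N_\lambda$ with
$$p\nmid \int_Wu .$$
Each $N_\lambda$ is a $P$-equivariant bundle on $W$.

**Step 2: a faithful representation.** As in [KM], choose a basis $\epsilon_1,\dots,\epsilon_s$ of $\widehat C$ such that $\epsilon_i$ minimizes $\operatorname{ind}$ outside the span of $\epsilon_1,\dots,\epsilon_{i-1}$. Put $a_i=\operatorname{ind}(\epsilon_i)$. Then
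$$a_i\mid\operatorname{ind}(\lambda)\quad\text{whenever the $i$th coordinate of $\lambda$ is nonzero.} \tag{3}$$

Take the direct sum of irreducible representations of weights $\epsilon_i$ and dimensions $a_i$. It is faithful on $C$, hence on $P$. It remains to show that $\sum a_i\le n$.

**Step 3: shifting the Chern roots.** Introduce formal Chern roots $x_{\lambda,j}$ of the $N_\lambda$. Let $R$ be the graded ring of integer polynomials in them that are symmetric in $j$ for each $\lambda$. Let $\phi:R\to\mathbb Z$ be integration over $W$. It vanishes outside degree $d$.

Let $\tilde\lambda\in\{0,\dots,p-1\}^s$ be the coordinate vector of $\lambda$, and put $t=(t_1,\dots,t_s)$. Define a $\mathbb Z[t]$-algebra automorphism $\sigma$ of $R[t]$ by
$$x_{\lambda,j}\longmapsto x_{\lambda,j}+\tilde\lambda\cdot t .$$
This is a version of the coaction of a central subgroup used in group cohomology [BH]. Extend $\phi$ linearly over $\mathbb Z[t]$.

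*Claim.* For $\beta\in R$, the reduction of $\phi(\sigma\beta)$ modulo $p$ lies in $\mathbb F_p[t_1^{a_1},\dots,t_s^{a_s}]$.

We may take $\beta$ homogeneous of degree $d+M$ with $M\geq0$. Then $F=\phi(\sigma\beta)$ is homogeneous of degree $M$ in $t$.

Write $\beta$ as a polynomial in the $c_k(N_\lambda)$. Substitute $\gamma_k(N_\lambda;q^{\tilde\lambda})$ for $c_k(N_\lambda)$, where $q=(q_1,\dots,q_s)$. The result is a polynomial
$$\sum_\mu\kappa_\mu q^\mu\in K_P(W)[q_1,\dots,q_s]$$
that satisfies the rotation condition: $\kappa_\mu$ has weight $\mu\bmod p$.

Put $f(q)=\sum_\mu\chi(\kappa_\mu)q^\mu$. It has two properties.

- By (1) and (3), $a_i$ divides the coefficient of $q^\mu$ whenever $p\nmid\mu_i$.
- By (2), $f(e^{t_1},\dots,e^{t_s})=F(t)+{}$terms of degree $>M$. So the expansion of $f$ in the $q_j-1$ is $F(q_1-1,\dots,q_s-1)$ plus terms of degree $>M$.

Suppose $t_1^{b_1}\cdots t_s^{b_s}$ has coefficient prime to $p$ in $F$, and fix $i$. Expand $f$ in powers of the $q_j-1$ with $j\ne i$. Let $g\in\mathbb Z[q_i]$ be the coefficient of $\prod_{j\ne i}(q_j-1)^{b_j}$.

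By the second property, $g=(q_i-1)^{b_i}w$ with $p\nmid w(1)$. By the first, $a_i$ divides the coefficient of $q_i^k$ in $g$ whenever $p\nmid k$. Lemma 3.1 gives $a_i\mid b_i$, which proves the claim.

**Step 4: counting degrees.** Put $B=\mathbb F_p[t]/(t_1^{a_1},\dots,t_s^{a_s})$. For $\beta\in R$, the constant term of $\phi(\sigma\beta)$ is $\phi(\beta)$. By the claim and linearity,
$$\phi(\sigma\beta)=\phi(\beta)\quad\text{in }B,\qquad\text{for all }\beta\in R[t].$$

Let $v\in R$ be homogeneous of degree $>d$, and take $\beta=v\,\sigma^{-1}(u)$. Then $\phi(\beta)=0$ for degree reasons. On the other hand,
$$\phi(\sigma\beta)=\phi(\sigma(v)\,u)=\bar v\,\phi(u),$$
where $\bar v\in\mathbb Z[t]$ is obtained from $\sigma(v)$ by setting all $x_{\lambda,j}=0$. Since $p\nmid\phi(u)$, we get $\bar v=0$ in $B$.

Because $X$ is connected and the action is faithful, $C$ acts faithfully on $TX|_W$. So $\widehat C$ has a basis $\lambda_1,\dots,\lambda_s$ with $r_i=\operatorname{rk}N_{\lambda_i}\ge1$. We have $d+\sum r_i\le n$. The linear forms $\ell_i=\tilde\lambda_i\cdot t$ generate $B$.

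Taking $v=\prod_i c_{r_i}(N_{\lambda_i})^{k_i}$ shows that
$$\prod_i\ell_i^{k_ir_i}=0\ \text{ in }B\qquad\text{whenever }\sum_i k_ir_i>d .$$
Every monomial in the $\ell_i$ of degree greater than $d+\sum(r_i-1)$ is divisible by such a product. So $B$ vanishes above that degree. But $B$ is nonzero in degree $\sum(a_i-1)$. Hence
$$\sum a_i\le d+\sum r_i\le n .$$
This proves (1).

For (2), components in one $P$-orbit have equal Chern numbers. So some $P$-invariant component $X_0$ has a Chern number prime to $p$. By (1), $P$ acts on $X_0$ through a quotient that embeds in $\mathrm{GL}_n(\mathbb C)$. By hypothesis this quotient is abelian. It therefore has a fixed point by the theorem of [tD] quoted in §1. ∎

## 4. Proof of Theorem B

The valuation $\nu$ extends uniquely to the field generated by the $p$-power roots of unity. It is therefore invariant under complex conjugation. For such a root $\zeta\ne1$, we have $\nu(1-\zeta)\le 1/(p-1)$.

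We argue by induction on $n$.

**Reductions.** We may replace $(P,X,E)$ by $(H,X',E')$ whenever $H\subset P$, $X'\subset X$ is an $H$-invariant union of components, and $E'\in K_H(X')$ satisfies
$$\nu([P:H])+\nu(\chi(E'))\le\nu(\chi(E)).$$
Writing $\chi(E)$ as a sum over $P$-orbits of components, we may thus assume that $X$ is connected.

Let $K$ be the kernel of the action, and put $G=P/K$. Write $\chi(E)$ as a sum over $P$-orbits of $K$-isotypic summands of $E$. In the same way, we may assume that $E$ is $\theta$-isotypic for a $P$-invariant irreducible representation $\theta$ of $K$.

By Clifford theory, $\theta$ extends to a projective representation of $P$ whose cocycle is inflated from $G$ and takes values in $p$-power roots of unity. So $E'=\mathrm{Hom}_K(\theta,E)$ is equivariant for a central extension of $G$ by a cyclic $p$-group, and this cyclic group acts on $E'$ by a faithful character. The extension has the same orbits as $P$, and $\chi(E)=\dim\theta\cdot\chi(E')$.

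We may therefore assume that $K$ is central and that $E$ has a faithful weight $\lambda$. Put $v=\nu(\chi(E))$. If $\nu(|G|)\le2v$, any point $x$ works. This covers $n=0$. From now on, assume $\nu(|G|)>2v$.

**Choosing a sector of the inertia groupoid.** Let $\xi$ be the character of $\chi_P(E)$. It satisfies $\xi(kg)=\lambda(k)\xi(g)$ for $k\in K$. So $|\xi|^2$ is a class function on $G$, and
$$\sum_{\bar g\in G}|\xi(g)|^2=|G|\,\langle\xi,\xi\rangle\in|G|\,\mathbb Z .$$
The identity contributes a term of valuation $2v<\nu(|G|)$. Hence some nontrivial conjugacy class contributes a term of valuation at most $2v$.

Let $g\in P\setminus K$ represent this class. Then $\xi(g)\neq0$. If $hgh^{-1}=kg$ with $k\in K$, then $\xi(g)=\lambda(k)\xi(g)$, so $k=1$. The class therefore has size $[P:C_P(g)]$, and
$$\nu([P:C_P(g)])+2\nu(\xi(g))\le2v. \tag{4}$$

**Localizing.** The Atiyah–Segal–Singer formula [AS] gives $\xi(g)=\sum_W\tau_W$, summed over the components of $X^g$, where
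$$\tau_W=\int_W\frac{\sum_\omega\omega\,\mathrm{ch}(E_\omega)}{\prod_j(1-\zeta_je^{y_j})}\,\mathrm{td}(W).$$
Here the $E_\omega$ are the eigenbundles of $g$ on $E|_W$. The $\zeta_j\ne1$ and $y_j$ are the eigenvalues and Chern roots of the conormal bundle.

The numbers $\tau_W$ are constant on $C_P(g)$-orbits. So there is a component $W$, with stabilizer $H\subset C_P(g)$, such that
$$\nu([C_P(g):H])+\nu(\tau_W)\le\nu(\xi(g)). \tag{5}$$
We have $\dim W<n$, since $g\notin K$.

A conormal eigenbundle of rank $r$ and eigenvalue $\zeta$ contributes its total symmetric power evaluated at $q=\zeta$:
$$\prod_{j=1}^r\frac1{1-\zeta e^{y_j}}=\sum_{i\ge0}\frac{\zeta^i}{(1-\zeta)^{r+i}}\;h_i(e^{y_1}-1,\dots,e^{y_r}-1).$$
Here $h_i$ is the complete symmetric polynomial. The factor $h_i(\cdots)$ is the Chern character of a class in $K_H(W)$, and it has no terms of degree less than $i$.

It follows that $\tau_W$ is a finite sum of terms $\alpha\,\chi(W,F)$ with $F\in K_H(W)$. Each $\alpha$ is a root of unity divided by at most $\operatorname{codim}W+\dim W=n$ factors $1-\zeta$. Hence some such $F$ satisfies
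$$\nu(\chi(W,F))\le\nu(\tau_W)+\frac n{p-1}. \tag{6}$$

Combine (4), (5) and (6). Since the left side below is an integer,
$$\nu([P:H])+2\nu(\chi(W,F))\le2v+\Big\lfloor\frac{2n}{p-1}\Big\rfloor .$$
The induction hypothesis for $(H,W,F)$ now gives the bound.

**Sharpness.** Let $X$ be an abelian variety with an ample line bundle $L$ of type $(1,\dots,1,p^k)$. Then $\chi(L)=p^k$. A finite $p$-subgroup of Mumford's theta group acts on $L$ and induces a group of $p^{2k}$ translations of $X$ [M, §§16, 23]. Every orbit has size $p^{2k}$.

Letting $k$ grow shows that the coefficient $2$ is optimal. For $p>2n+1$, the sum in the theorem vanishes and equality holds. ∎

## 5. Proof of Theorem C

Varieties in this section are complex and projective. We use equivariant resolution of singularities and of rational maps. In particular, we may assume that $P$ acts faithfully and regularly on $X$.

### 5.1 A dimension invariant of p-groups

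Let $P$ act on a smooth connected variety $W$ with kernel $K$. Then $K$ acts on each $P$-linearized line bundle by a $P$-invariant character, its weight. Call $W$ *admissible* for $P$ if:

- **(i)** some $P$-equivariant coherent sheaf on $W$ has Euler characteristic prime to $p$;
- **(ii)** the weights of linearized line bundles separate the elements of $K$.

Condition (ii) implies that $K$ is central and that every character of $K$ is such a weight. In (i) it is enough to find a virtual class. So (i) passes along proper pushforwards, and along birational pullbacks between smooth varieties.

Let $\delta(P)$ be the least dimension of an admissible variety. A variety admissible for $P$ is admissible for all subgroups of $P$.

**Lemma 5.1.** In the setting of Theorem C, every subquotient $H/N$ of $P$ has $\delta(H/N)\le n$.

*Proof.* Modulo $p$, the number $\chi(\mathcal O_X)$ is the sum of the multiplicities of the linear characters in $\chi_H(\mathcal O_X)$. Group these characters by their restrictions to $N$. We find a linear character $\psi$ of $H$ such that the $N$-invariant part of $\chi_H(\mathcal O_X\otimes\psi^{-1})$ has dimension prime to $p$.

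Let $Y$ be a smooth $H/N$-equivariant model of $X/N$. After modifying $X$, we have an equivariant morphism $f:X\to Y$. The class $(Rf_*\mathcal O_X\otimes\psi^{-1})^N$ verifies (i). Condition (ii) holds because $H/N$ acts faithfully on $Y$. ∎

The next three statements concern an arbitrary finite $p$-group $P$.

**Lemma 5.2.** Let $W$ be admissible, and let $Z\subset P$ be central of order $p$. There is an admissible variety of the same dimension on which $Z$ acts trivially.

*Proof.* We may assume $Z\cap K=1$. Let $Y$ be a smooth $P$-equivariant model of $W/Z$. After modifying $W$, we have an equivariant morphism $f:W\to Y$. Pushing forward gives (i).

The kernel of the action on $Y$ is $K\times Z$. Let $L$ be a linearized line bundle on $W$ of weight $\lambda$. The generic fibre of $f_*L$ is the regular representation of $Z$. So for each character $\epsilon$ of $Z$, the $\epsilon$-eigensheaf has rank one. Its double dual is a linearized line bundle of weight $(\lambda,\epsilon)$. This gives (ii). ∎

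The next lemma uses dévissage of Euler characteristics, as in [ELW].

**Lemma 5.3.** Let $W$ be admissible. Suppose some equivariant coherent sheaf supported on a proper closed subset has Euler characteristic prime to $p$. Then $\delta(P)<\dim W$.

*Proof.* Choose such a sheaf $F$ with minimal support $S$, and give $S$ its reduced structure. Filtering by powers of the ideal of $S$, we may assume that $F$ is an $\mathcal O_S$-module.

Let $S_j$ be the irreducible components of $S$. The kernel and cokernel of $F\to\bigoplus_jF|_{S_j}$ have smaller support, so $p\nmid\sum_j\chi(F|_{S_j})$. Some invariant component therefore has $p\nmid\chi(F|_{S_j})$. By minimality, $S$ is irreducible.

Take an equivariant embedded resolution $S'\subset W'$ of $S\subset W$, with $g:S'\to S$ birational. The classes of $Rg_*g^*F$ and $F$ differ by sheaves of smaller support, so $p\nmid\chi(g^*F)$.

Let $D=\mathbb P(N_{S'/W'})$, which has dimension $\dim W-1$. The pullback of $g^*F$ to $D$ verifies (i).

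For (ii), suppose $h\in P$ acts trivially on $D$ and on $\mathcal O_D(-1)$. Then $h$ acts trivially on $TW'|_{S'}$, hence on $W'$. So $h\in K$. The elements of $K$ are separated by line bundles pulled back from $W$. Thus $D$ is admissible. ∎

**Proposition 5.4.** Put $d=\delta(P)$.

- **(a)** $p-1$ divides $d$.
- **(b)** Each central subgroup $Z$ of order $p$ acts nontrivially in some irreducible representation of $P$ of dimension at most $p^{d/(p-1)}$.
- **(c)** If $P$ is nonabelian, it has a subgroup $H$ with $[P:H]\le p^{d/(p-1)}$ and $\delta(H)<d$.

*Proof.* Let $W$ be admissible of dimension $d$, with kernel $K$.

By Hilbert's Theorem 90, an equivariant sheaf $E$ of trivial weight is equivariantly isomorphic to $\mathcal O^{\operatorname{rk}E}$ over an invariant dense open set. The difference of their classes is a combination of sheaves with proper support. Lemma 5.3 therefore gives
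$$\chi(E)\equiv\operatorname{rk}(E)\,\chi(\mathcal O_W)\pmod p\qquad\text{for all $E$ of trivial weight.} \tag{7}$$
This extends to $\mathbb Z_{(p)}$-linear combinations.

By (i), some sheaf of a single weight has Euler characteristic prime to $p$. By (1), that weight extends to a linear character of $P$. Twisting by the inverse of this character and applying (7), we find that
$$p\nmid\chi(\mathcal O_W).$$

(a) Let $k>0$ be prime to $p$, and let $x_i$ be the Chern roots of $TW$. Let $\rho$ be Bott's class for the $k$th Adams operation, applied to $\Omega_W$. It is an integer polynomial in the exterior powers of $\Omega_W$, of rank $k^d$, with
$$\mathrm{ch}\,\rho=\prod_i\frac{1-e^{-kx_i}}{1-e^{-x_i}}.$$
The class $\Theta=k^{-d}\sum_{i=0}^d(1-k^{-d}\rho)^i$ has trivial weight, rank $k^{-d}$, and Chern character $1/\mathrm{ch}\,\rho$. Hence
$$\chi(\Theta)=\int_W\prod_i\frac{x_i}{1-e^{-kx_i}}=\chi(\mathcal O_W).$$
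Now (7) gives $k^d\equiv1\pmod p$. Taking $k$ to be a primitive root modulo $p$ proves (a).

(b) By Lemma 5.2, we may choose $W$ with $Z\subset K$. Let $L$ be a linearized line bundle whose weight $\lambda$ is nontrivial on $Z$.

As in [KZ], we use the fact that $p^{d/(p-1)}\mathrm{td}_d$ is a polynomial in Chern classes with coefficients in $\mathbb Z_{(p)}$ [Hi, Lemma 1.7.3]. Substitute $\gamma_i(TW;1)$ for $c_i$ in this polynomial. We get a class $\kappa$ of trivial weight with $\mathrm{ch}\,\kappa=p^{d/(p-1)}\mathrm{td}_d(W)$. Therefore
$$\chi(\kappa\otimes L)=p^{d/(p-1)}\chi(\mathcal O_W).$$
By (1), $\operatorname{ind}(\lambda)\le p^{d/(p-1)}$.

(c) Choose $Z$ central of order $p$ inside $[P,P]$. Take $W$, $L$ and $\lambda$ as in (b). No linear character of $P$ extends $\lambda$, so $p\mid\chi(L)$ by (1).

Take an irreducible representation of weight $\lambda$ and dimension at most $p^{d/(p-1)}$. It is induced from a linear character $\psi$ of a subgroup $H$. Thus $[P:H]\le p^{d/(p-1)}$, and $\psi=\lambda$ on $H\cap K$.

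Suppose $\delta(H)=d$. Then (7) holds for $H$. Applied to $L\otimes\psi^{-1}$, it gives $\chi(L)\equiv\chi(\mathcal O_W)\not\equiv0\pmod p$. This is a contradiction, so $\delta(H)<d$. ∎

### 5.2 The upper bounds

We return to the group $P$ of Theorem C.

**Part (3).** Apply Lemma 5.1 and Proposition 5.4(b). For a $p$-group with cyclic centre, a representation that is nontrivial on the central subgroup of order $p$ is faithful.

**The first bound in (1).** We have $\delta(P)=j(p-1)$ with $j\le m$. By Proposition 5.4, either $P$ is abelian, or passing to a subgroup of index at most $p^j$ lowers $j$. Iterating gives an abelian subgroup of index at most $p^{m+(m-1)+\dots+1}$.

For the second bound we use two results from group theory.

- *Isaacs–Passman* [IP]. If all irreducible character degrees of a finite group divide $p^a$, then the group has an abelian subgroup of index dividing $p^{4a}$.
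- *Chermak–Delgado* [I, Theorem 1.41]. A finite group with an abelian subgroup of index $i$ has a characteristic abelian subgroup of index at most $i^2$.

**Metabelian subquotients.** We claim that every irreducible representation of a metabelian subquotient of $P$ has dimension at most $p^m$.

Let $S$ be the image of such a representation. It has cyclic centre. Choose $A$ maximal among the abelian subgroups of $S$ containing $[S,S]$. Then $A$ is normal and self-centralizing.

Let $U$ be any faithful irreducible representation of $S$, and let $\mu$ be a character occurring in $U|_A$. The stabilizer of $\mu$ contains $[S,S]$, so it is normal and fixes every conjugate of $\mu$. These conjugates separate the elements of $A$. So the stabilizer centralizes $A$, and hence equals $A$. By Clifford theory, $\dim U=[S:A]$.

Thus all faithful irreducible representations of $S$ have the same dimension. By Lemma 5.1 and Proposition 5.4(b), this dimension is at most $p^m$. This proves the claim.

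**The second bound in (1), and part (2).** Let $\ell+1$ be the derived length of $P$. We may assume $\ell\ge1$.

Let $H\subset P$ be nonabelian. The claim and Isaacs–Passman, applied to $H/H''$, give a subgroup $H_1\subset H$ with $[H:H_1]\le p^{4m}$ and $H_1'\subset H''$. So $H_1$ has smaller derived length than $H$. After at most $\ell$ such steps, we reach an abelian subgroup of $P$ of index at most $p^{4m\ell}$.

It remains to bound $\ell$. The group $P$ embeds in the product of its quotients with cyclic centre. By (3), each of these lies in $\mathrm{GL}_{p^m}(\mathbb C)$. Being monomial, each is an extension of a $p$-subgroup of the symmetric group $S_{p^m}$ by an abelian normal subgroup. Hence $\ell\le m$.

By Chermak–Delgado, $P$ has a normal abelian subgroup with quotient $Q$ of order at most $p^{8m\ell}$. The derived subgroup $Q^{(\ell-1)}$ is nontrivial. It lies in the $2^{\ell-1}$th term of the lower central series of $Q$. So
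$$2^{\ell-1}\le\nu(|Q|)\le8m\ell\le8m^2 .$$
Thus $\ell\le2\log_2(4m)$. This proves (2) and the second bound in (1).

### 5.3 The lower bound and Corollary D

Let $\zeta$ be a primitive $p$th root of unity. The torus $T=\mathbb Z[\zeta]\otimes_{\mathbb Z}\mathbb C^*$ has dimension $p-1$.

**The lower bound.** Let $\Sigma$ be a Sylow $p$-subgroup of $S_m$. Minkowski's group $\Gamma=\langle\zeta\rangle\wr\Sigma$ has order $p^{m+\nu(m!)}$ and acts faithfully on $T^m$. Hence
$$P_k=T^m[p^k]\rtimes\Gamma\subset\mathrm{Cr}_n .$$

An abelian subgroup contained in $T^m[p^k]$ has index at least $|\Gamma|$. Any other abelian subgroup meets $T^m[p^k]$ inside the fixed subgroup of some $\gamma\ne1$ in $\Gamma$. The index of that fixed subgroup in $T^m[p^k]$ tends to infinity with $k$.

So for large $k$, every abelian subgroup of $P_k$ has index at least $|\Gamma|$. This completes the proof of Theorem C. ∎

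**Proof of Corollary D.** The group $p_+^{1+2k}$ has centre of order $p$, and its irreducible representations that are nontrivial on the centre have dimension $p^k$. By Lemma 5.1 and Proposition 5.4(b), an embedding in $\mathrm{Cr}_n$ requires $n\ge k(p-1)$.

For the converse we adapt Reichstein's central product construction [D]. Put $\pi=1-\zeta$. The group $T[\pi^2]\rtimes\langle\zeta\rangle$ is isomorphic to $U_3(\mathbb F_p)$, has centre $T[\pi]$, and acts faithfully on $T$.

Let $Z_0$ be the kernel of the product map $T[\pi]^k\to T[\pi]$. Then $p_+^{1+2k}=U_3(\mathbb F_p)^k/Z_0$ acts faithfully on $T^k/Z_0$. This is a torus of dimension $k(p-1)$, hence a rational variety. ∎
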